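\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bx}{\mathbf x}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bp}{\mathbf p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\loss}{loss}

\begin{document}

\title[Elliptic curves of bounded conductor]{On the number of elliptic curves of bounded conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
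\subjclass[2020]{11G05 (11D59, 11J68, 11R16)}

\begin{abstract}
We prove that there are $O(X^{1-\delta})$ elliptic curves over $\QQ$ of conductor at most $X$, for an absolute constant $\delta>0$. This improves the bound $O(X^{1+\varepsilon})$ of Duke and Kowalski, without using the $abc$ conjecture or Vojta's conjecture. It follows that almost all integers, and almost all primes, are not conductors, as Howe and Joshi conjectured. The main tool is a bound for the solutions of a short linear family of cubic Thue--Mahler equations whose primes may change with the equation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Elliptic curves ordered by conductor}

Let $N_E$ be the conductor of an elliptic curve $E$ over $\QQ$. We are concerned with the counting function
\[
 \mathcal N(X)=\#\{E/\QQ\text{ up to isomorphism}:N_E\le X\}.
\]
Watkins~\cite{watkins} conjectured that $\mathcal N(X)\sim cX^{5/6}$, and a lower bound of this order is known~\cite{fnt}. Bounds for a single conductor go back to Brumer and Silverman~\cite{brumer-silverman}. In 2000, Duke and Kowalski~\cite{dk} proved
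\begin{equation}\label{e:dk}
 \mathcal N(X)\ll X^{1+\varepsilon}.
\end{equation}
Shankar, Shankar and Wang~\cite{ssw} obtained asymptotic formulae for certain subfamilies, in which the $j$-invariant is small and the quotient of the discriminant by the conductor is restricted. For the ordering by discriminant, Chan and Koymans~\cite{ck} proved the expected formula among curves with $c_4\le X^{8/3-\varepsilon}$.

We save a power of $X$ in~\eqref{e:dk}, with no restriction on the curves.

\begin{theorem}\label{T:main}
There is an absolute constant $\delta>0$ such that $\mathcal N(X)\ll X^{1-\delta}$.
\end{theorem}

We do not compute $\delta$, and the method does not reach the exponent $5/6$. Jeong, Oh and Park~\cite{jop} have deduced the full conjecture of Watkins from Vojta's conjecture with truncated counting functions, applied in arbitrarily large dimension. Their paper also reports a very recent announcement by OpenAI of a proof of Vojta's conjecture. Granting that announcement, their conclusion is stronger than ours. Our proof is independent of both works. We know of no earlier power saving in~\eqref{e:dk}, even under the $abc$ conjecture.

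\subsection{The set of conductors}

Howe and Joshi~\cite{hj} conjectured that conductors have density zero among the integers, and that prime conductors have density zero among the primes. Theorem~\ref{T:main} gives both statements.

\begin{corollary}
Only $O(X^{1-\delta})$ integers up to $X$ are conductors of elliptic curves over $\QQ$. Moreover, the series $\sum_E 1/N_E$ converges.
\end{corollary}

\subsection*{Notation}

We write $u\sim U$ for $U\le u<2U$. The sum of the absolute values of the coefficients of a polynomial $f$ is $\|f\|$. The letter $c$, when it is not a coefficient, denotes a positive constant. We often use two standard facts. A nonzero integer of size $X^{O(1)}$ has $O(\log X/\log\log X)$ prime factors, and only $X^{o(1)}$ integers of size $X^{O(1)}$ are composed of these primes.

\section{Overview of the proof}

\subsection{Thue--Mahler equations}

The $2$-torsion of a curve determines a binary cubic form $F$ of discriminant $D$. The curve itself corresponds to a primitive vector $\bx\in\ZZ^2$, and its discriminant is essentially $DF(\bx)^2$ (compare~\cite{bgr,ssw}). Its conductor is essentially $|D|n$, where $n$ is the product of the primes dividing $F(\bx)$ but not $D$. There are $X^{1+o(1)}$ choices of $(F,n)$, and we must show that few of them admit a vector $\bx$.

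At each place $v$ the vector $\bx$ approximates a root of $F$ with some precision $e^{-\lambda_v}$, and $\sum_v\lambda_v$ is at least about $3\log|\bx|$. A gap principle needs only a total larger than $2\log|\bx|$. We can therefore afford to lose a third of the approximation.

\subsection{The main counting argument}

If the theorem fails, the box principle gives many solutions whose forms are $F_0+t_1F_1+\dots+t_kF_k$ with small integers $t_i$. We construct an auxiliary form of bounded degree in $\bx$ and large degree in $t$. Forms of this shape, linear in the large variables, were used for Pell's equation by Diao~\cite{diao}, within the approximate determinant method of Heath-Brown and Reuss~\cite{reuss}.

The main difficulty is that the primes vary with $t$. We call a prime \emph{fixed} if it is shared by all the solutions, and \emph{moving} if we know only that it divides the value of a polynomial $G(t)$. Fixing a prime loses no approximation, but imposes congruences on the forms. Moving primes are handled by making the auxiliary form vanish along $G=0$. This causes a loss when their exponents in $F(\bx)$ are unequal.

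When $|\bx|$ exceeds every power of $X$, we differentiate the auxiliary form along the level sets of the $j$-invariant and apply a Wronskian argument. This belongs to the tradition of Thue, Siegel and Dyson (see~\cite{bombieri,chudnovsky}). Interpolation at many centres along solutions of a differential equation also occurs in~\cite{pi}. When $|\bx|\le X^{O(1)}$, we show that $\bx$ is a rational function of $t$, and then exclude the resulting polynomial identity.

\subsection{The ranges}

Section~\ref{s:unramified} keeps $F$ constant and varies $n$. Section~\ref{s:ramified} varies $F$ and fixes a divisor $q$ of $D$, which is possible when $q$ is smaller than $|D|^{1/2}$. These arguments suffice unless $D$ has a divisor very close to $|D|^{1/2}$. That critical range is treated in Section~\ref{s:critical}. In Section~\ref{s:proof} we check that one of the arguments always applies.

\section{Prerequisites}

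\subsection{Binary cubic forms}

Let $F=ax^3+bx^2y+cxy^2+dy^3$ have discriminant $D(F)$. Its Hessian is
\[
 H_F=(b^2-3ac)x^2+(bc-9ad)xy+(c^2-3bd)y^2.
\]
Its cubic covariant $J_F$ has leading coefficient $2b^3-9abc+27a^2d$, and
\begin{equation}\label{e:syzygy}
 4H_F^3-J_F^2=27D(F)F^2.
\end{equation}
When $D(F)F(\bx)\ne0$, put $j(F,\bx)=256H_F(\bx)^3/(D(F)F(\bx)^2)$. This depends only on the cross-ratio of $\bx$ and the three roots of $F$.

The second part of the next lemma is a simple case of Ekedahl's sieve.

\begin{lemma}\label{L:forms}
Let $W,r_0\ge1$, and consider integral forms with $\|F\|\le W$. There are $O(W)$ with $H_F=0$ and $O(W^2)$ with $D(F)=0$. The number of $(F,r)$ with $H_F\ne0$ and $r\mid H_F$, where $r\ge r_0$ is squarefree and prime to $3$, is $O(W^\varepsilon(W^4/r_0+W^3))$.
\end{lemma}

\begin{proof}
The first two bounds count the forms $m\ell^3$ and $\ell^2\ell'$, with $\ell,\ell'$ linear. For the third, the forms with $b^2=3ac$ contribute $O(W^{2+\varepsilon})$. Any other triple $(a,b,c)$ allows $O(W^\varepsilon)$ values of $r$, and then determines $d$ modulo $r/\gcd(r,a,b,c)$. The sum of $\gcd(a,b,c)$ over nonzero triples is $O(W^3)$.
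\end{proof}

Let $q,n$ be coprime, squarefree and prime to $6$. For $\rho\bmod qn$, let $\Lambda=\Lambda(q,n,\rho)$ be the lattice of integral cubic forms with
\[
 qn\mid F(\rho,1),\qquad q\mid F_x(\rho,1).
\]
It has index $q^2n$. Let $\Lambda^*(U)$ count the nonzero vectors of length at most $1/U$ in the dual lattice. The transference theorems give
\begin{equation}\label{e:transfer}
 \#\{F\in\Lambda:\|F\|\le U\}\ll \frac{U^4}{q^2n}\bigl(1+\Lambda^*(U)\bigr).
\end{equation}
They also show that $\Lambda$ has a basis of forms of norm $O(U)$ if $\Lambda^*(U)=0$.

\begin{lemma}\label{L:lattices}
For $U\ge1$, the sum of $\Lambda^*(U)$ over $q\sim q_0$, $n\sim n_0$ and $\rho\bmod qn$ is
\[
 \ll(q_0n_0)^{2+\varepsilon}
 \left(\frac1U+\frac{q_0}{U^2}+\frac{q_0n_0}{U^3}+\frac{q_0^2n_0}{U^4}\right).
\]
\end{lemma}

\begin{proof}
The dual lattice is generated by $\ZZ^4$, $(\rho^3,\rho^2,\rho,1)/qn$ and $(3\rho^2,2\rho,1,0)/q$. Write a dual vector in lowest terms as $(w_0,\dots,w_3)/q'n'$, with $q'\mid q$ and $n'\mid n$. Put $f=w_0x^3+3w_1x^2y+3w_2xy^2+w_3y^3$. Modulo a prime dividing $q'n'$, this form is nonzero and divisible by $(\rho x+y)^2$. It is divisible by $(\rho x+y)^3$ if the prime divides $n'$. Hence $f$ determines $\rho\bmod q'n'$, and we have $q'\mid D(f)$ and $n'\mid H_f$.

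Suppose that $q'\sim q_1$ and $n'\sim n_1$, so that $\|f\|\ll W=q_1n_1/U$. By Lemma~\ref{L:forms}, the number of triples $(f,q',n')$ is
\[
 \ll(q_0n_0)^\varepsilon\bigl(Wq_1n_1+W^2q_1+W^3+W^4/n_1\bigr).
\]
Each extends to $O((q_0n_0/q_1n_1)^2)$ choices of $(q,n,\rho)$. Now sum over dyadic $q_1,n_1$.
\end{proof}

For $Y\ge1$ and $A_0\ge Y^{2/3}$, Chan and Koymans~\cite[Theorem~1.2]{ck} proved unconditionally that
\begin{equation}\label{e:ck}
 \#\{(u,v)\in\ZZ^2:u\sim A_0,\ 0<|u^3-v^2|\le1728Y\}
 \ll A_0^\varepsilon\bigl(Y^{2/3}+Y^{1/6}A_0^{1/4}\bigr).
\end{equation}

\begin{lemma}\label{L:bad}
Let $2\le Z\le Q$. Call a primitive $\bx\in\ZZ^2$ with $|\bx|\asymp Q$ exceptional if some integral cubic form satisfies
\[
 \|F\|\le Q,\qquad 0<|F(\bx)|\le Z,\qquad |D(F)|\le Q^2Z.
\]
There are $O(Q^{11/6+\varepsilon}Z^{O(1)})$ exceptional vectors.
\end{lemma}

\begin{proof}
We may assume that $Z$ is large. If $D(F)=0$, then $F=\ell^2\ell'$ with $\ell$ primitive, $\|\ell\|\ll Q^{1/2}$ and $|\ell(\bx)|\le Z$. This gives $\ll\sum_\ell ZQ/\|\ell\|\ll ZQ^{3/2}$ vectors.

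Suppose that $D(F)\ne0$ and, by symmetry, that $|x_2|\ge|x_1|$. Complete $\bx$ to a basis $(\bx,\mathbf y)$ of $\ZZ^2$ so that
\[
 f(z)=F(z\bx+\mathbf y)=az^3+bz^2+cz+d
\]
has $|b|\le3|a|\le 3Z$. Put $\beta=-y_2/x_2$. This fraction determines $\bx$ up to $O(1)$ choices, and distinct values of $\beta$ are $\gg Q^{-2}$ apart. Since $|\beta\bx+\mathbf y|\ll1/Q$, we have
\[
 f(\beta)\ll Q^{-2},\qquad f'(\beta)\ll1,\qquad f''(\beta)\ll Q^2.
\]
Let $H=H_F(\bx)$ and $J=J_F(\bx)$. Expanding about $\beta$ gives $H=f''(\beta)^2/4+O(Z)$ and $D(F)\ll f''(\beta)^2+Z^2$. Also, $(a,b,H,J)$ determines $f$.

There are $Z^{O(1)}$ polynomials $f$ with $|H|<Z^{10}$. Each confines $\beta$ to $O(1)$ intervals of length $O(Q^{-2/3})$, and so gives $O(Q^{4/3})$ vectors. Otherwise $H\sim A_0$ with $Z^{10}\le A_0\ll Q^4$. Then $f$ confines $\beta$ to $O(1)$ intervals of length $O(Q^{-1}A_0^{-1/4})$, and gives $O(QA_0^{-1/4})$ vectors. By~\eqref{e:syzygy}, we may count the pairs $(4H,4J)$ using~\eqref{e:ck} with $Y\asymp Z^4\min(A_0,Q^2)$. The lemma follows on summing over $A_0$.
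\end{proof}

\subsection{Integral points on varieties}

Let $f\in\ZZ[t,z]$ be absolutely irreducible, of bounded degree, and of degree at least $2$ in $z$. Heath-Brown~\cite[Theorem~15]{hb} shows, uniformly in the coefficients, that
\begin{equation}\label{e:hb}
 \#\{(t,z)\in\ZZ^2:|t|\le R,\ |z|\le W,\ f(t,z)=0\}\ll(RW)^\varepsilon R^{1/2}.
\end{equation}

Now let $V\subseteq\mathbb A^k$ be an irreducible complex variety, with $k\le4$. Suppose that $V$ is defined over $\QQ$ and has dimension $m\ge1$ and degree $d$. By Marmon~\cite{marmon}, its integral points in $[-R,R]^k$ lie on $O_{d,\varepsilon}(R^{md^{-1/m}+\varepsilon})$ hypersurfaces of degree $O_{d,\varepsilon}(1)$, none containing $V$. Fix $d_*$ with $4d_*^{-1/4}<1/200$.

A subset of $V$ is \emph{$d$-dense} if every polynomial of degree at most $d$ vanishing on it vanishes on $V$. In the next lemma, $\cC$ is a set with a map to $\ZZ^k\cap[-R,R]^k$, and density refers to the image.

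\begin{lemma}\label{L:descent}
Suppose that there is a $d$ with the following property. For every irreducible $V$ of degree at most $d_*$, the elements of $\cC$ above $V$ fail to be $d$-dense after at most $d$ of them are removed. Then $\#\cC\ll_d R^{1/50}$.
\end{lemma}

\begin{proof}
We show by induction on $m$ that $O(R^{m/200})$ elements lie above an irreducible $V$ of dimension $m$ and bounded degree. For $m=0$ this is the hypothesis. For $m\ge1$ we cut $V$ by hypersurfaces and use B\'ezout's theorem. If $\deg V\le d_*$, the hypothesis provides one hypersurface. If $V$ is not defined over $\QQ$, we intersect it with a conjugate. Otherwise Marmon's theorem provides $O(R^{1/200})$ hypersurfaces.
\end{proof}

Suppose that $\deg V\le d_*$. The ideal $I(V)$ is generated in bounded degree, so its reduced Gr\"obner basis in the graded lexicographic order has degree at most an absolute constant $d_1$ (see~\cite{dube}). A polynomial is \emph{standard} if none of its monomials is a leading monomial of $I(V)$. Let $f^\flat$ be the standard polynomial congruent to $f$, and let $N(B)$ count the standard monomials of degree at most $B$.

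\begin{lemma}\label{L:normal}
Suppose that $R\ge2$ and that $V\cap\ZZ^k\cap[-R,R]^k$ is $d_1$-dense in $V$.
\begin{enumerate}
\item For $B'\ge B\ge1$ we have $N(B')\le(B'/B)^4N(B)$.
\item If $\deg f\le B$, then $\deg f^\flat\le B$ and $\|f^\flat\|\le R^{O(B)}\|f\|$. There is a positive integer $g\le R^{O(1)}$, depending only on $V$, such that $g^Bf^\flat$ is integral whenever $f$ is.
\item There are $O(1)$ vector fields $\partial$ that preserve $I(V)$ and span the tangent space at every smooth point. Their coefficients are integral polynomials of bounded degree and norm $R^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divisors of standard monomials are standard. After homogenizing, a double count gives $(B+1)N(B+1)\le(B+k+1)N(B)$, which implies (1).

An element of the Gr\"obner basis is determined by its leading monomial and by its vanishing on the dense set. By Cramer's rule, its coefficients are rational numbers of height $R^{O(1)}$. Give the variables bounded positive integer weights, so that in each basis element the leading monomial is strictly the heaviest. Then (2) follows by induction on the weight of a monomial.

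For (3), let $m=\dim V\ge1$. Take $\partial f$ to be the Jacobian determinant of $f$, of $m-1$ coordinates and of $k-m$ basis elements, and clear denominators.
\end{proof}

\begin{lemma}\label{L:multiplicity}
Suppose that a polynomial of degree at most $B$ is nonzero on $V$, and that its restriction vanishes to order $S\ge1$ at finitely many smooth points. Then these points are not $d$-dense for $d\ge4B\deg V/S$.
\end{lemma}

\begin{proof}
For $V=\mathbb A^m$, the theorem of Waldschmidt and Skoda~\cite{waldschmidt,skoda} puts the points on a hypersurface of degree at most $mB/S$. In general, take a generic linear projection $V\to\mathbb A^m$, which is finite and is \'etale at the given points. The norm of the polynomial has degree at most $B\deg V$ and vanishes to order $S$ at their images.
\end{proof}

\section{Large families}

\subsection{Pairs}

A \emph{pair} is $(F,\bx)$, where $F$ is the index form of the maximal order of an \'etale cubic $\QQ$-algebra, $\bx\in\ZZ^2$ is primitive, and $F(\bx)\ne0$. Write $D=D(F)$. We use the following facts (see~\cite{bst}). There are $O(Y)$ algebras with $|D|\le Y$. The form $F$ is nonzero modulo every prime $p$, and $p^2\nmid F(\bx)$ if $\bx$ is a multiple root modulo $p$. We always have $v_p(D)\le5$. For $p\ge5$, a double root gives $v_p(D)=1$ and a triple root gives $v_p(D)=2$.

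Let $n$ be the product of the primes dividing $F(\bx)$ but not $D$. Let $r$ be the product of the primes $p\ge5$ dividing both $H_F(\bx)$ and $DF(\bx)$. A root $\bx$ modulo $p$ is multiple exactly when $p\mid H_F(\bx)$, so $r\mid D$. Write $r=r_1r_2$, where $r_1$ contains the primes with $p\parallel D$. By Evertse~\cite[Corollary~2]{evertse}, a cubic Thue--Mahler equation with nonzero discriminant and $\omega$ primes has at most $e^{O(\omega+1)}$ primitive solutions. Thus each $(F,n)$ with $|D|n\ll X$ belongs to $X^{o(1)}$ pairs.

Write a curve as $E:y^2=x^3+a_4x+a_6$, with integers $a_4,a_6$ and no prime such that $p^4\mid a_4$ and $p^6\mid a_6$. In the maximal order of $\QQ[x]/(x^3+a_4x+a_6)$, taken modulo $\ZZ$, the element $x$ has coordinates $g\bx$ with $\bx$ primitive. This defines a pair, and
\begin{equation}\label{e:curve}
 -3a_4=g^2H_F(\bx),\quad 27a_6=\pm g^3J_F(\bx),\quad
 -4a_4^3-27a_6^2=g^6DF(\bx)^2.
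\end{equation}
In particular $j(E)=j(F,\bx)$. A prime $p\ge5$ dividing $Dn$ is bad, and one dividing $gr$ is additive. Hence $|D|nr_1g_1^2\ll N_E$, where $g_1$ is the part of $g$ prime to $6Dn$.

From now on $X$ tends to infinity through a sequence. A \emph{large family} consists, for each $X$, of at least $X^{1-o(1)}$ pairs with distinct values of $j$. We require that these pairs, the \emph{members}, satisfy $|D|nr_1\ll X$ and come from curves of conductor at most $X^2$.

\begin{lemma}\label{L:exists}
If Theorem~\ref{T:main} is false, then a large family exists.
\end{lemma}

\begin{proof}
We have $\mathcal N(X)\ge X^{1-o(1)}$ along a sequence. For $j=0$ or $1728$ every bad prime $p\ge5$ is additive, so there are at most $X^{1/2+o(1)}$ such curves. The curves with any other given $j$ are quadratic twists of one another. They share a pair, and are determined by $\pm g$. The exponents in $g$ are bounded, so there are at most $X^{o(1)}(X/Y)^{1/2}$ of them if $|D|nr_1\sim Y$. Thus some $1\le Y\ll X$ supplies $(XY)^{1/2-o(1)}$ values of $j$. Replace $X$ by $(XY)^{1/2}$.
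\end{proof}

To \emph{refine} a large family is to pass to a subsequence and to subsets that still form a large family. A quantity taking $X^{o(1)}$ values can be made the same for all members by refining. A quantity in a compact metric space can be made to converge, uniformly over the members. We do both freely, and $o(1)$ is always uniform over the members.

\begin{lemma}\label{L:normalize}
After refining and changing variables, we have
\[
 |D|\sim T^4,\qquad n\sim n_0,\qquad T^4n_0=X^{1+o(1)},\qquad r=X^{o(1)},
\]
at most $T^4X^{o(1)}$ forms occur, and all members have the same type below.
\begin{itemize}
\item[I.] The form $F$ is irreducible, $\|F\|\le TX^{o(1)}$, and no prime $p\ge5$ dividing $Dn$ divides $F(1,0)$.
\item[II.] We have $F=y(x^2+cxy+dy^2)$, with $c\in\{0,1\}$ constant and $D=c-4d$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $|D|,n,r_1,r_2$ in dyadic ranges. Each algebra supplies at most $n_0X^{o(1)}$ members. Hence $T^4n_0=X^{1+o(1)}$ and $r_1=X^{o(1)}$, and at least $T^4X^{-o(1)}$ algebras occur in any refinement. Algebras that are not fields give type II, with $r_2=1$.

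For a field, reduction theory~\cite[Section~5]{bst} gives a form with
\[
 (a,b,c,d)\ll T(s^{-3},s^{-1},s,s^3)
\]
for some $s\ge1$. Since $a\ne0$, this box contains $O(T^4)$ integral forms. The forms $F(x+hy,y)$ with $|h|\le s^2$ are distinct and lie in a bounded dilate of the box. So a dyadic range of $s$ contains $O(T^4/s^2)$ fields, and we may assume that $s=X^{o(1)}$. As $r_2\mid H_F$ and $r_2\ll T^2$, Lemma~\ref{L:forms} now gives $r_2=X^{o(1)}$.

Finally, inclusion--exclusion gives $0\le h\le X^{o(1)}$ with $F(1,h)$ prime to every $p\ge5$ dividing $Dn$. Replace $F$ by $F(x,y+hx)$.
\end{proof}

\subsection{Weights}

Put $s=1$ in type I and $s=T$ in type II. Define
\[
 |\bx|_s=\max(|x|/s,s|y|),\qquad \tilde F(x,y)=T^{-1}F(sx,y/s).
\]
For every member, $|\bx|_s\ge1$, $\|\tilde F\|\le X^{o(1)}$ and $|D(\tilde F)|\ge1$. The roots of $\tilde F$ are therefore $X^{-o(1)}$ apart on the Riemann sphere. Moreover,
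\begin{equation}\label{e:covariants}
 \max(|H_F(\bx)|^{1/2},|J_F(\bx)|^{1/3})=T|\bx|_sX^{o(1)},\qquad
 \gcd(H_F(\bx)^2,J_F(\bx))=X^{o(1)}.
\end{equation}
The first estimate holds because the resultant of $H_F$ and $J_F$ is a nonzero constant times $D^3$. For the second, \eqref{e:syzygy} shows that the gcd divides a bounded power of $6r$.

Let $e_p=v_p(F(\bx))$ if $\bx$ is a simple root modulo $p$, and let $e_p=0$ otherwise. The \emph{weights} of a member are
\[
 \lambda_p=e_p\log p,\qquad
 \lambda_\infty=\max\bigl(0,\log(T|\bx|_s^3/|F(\bx)|)\bigr).
\]
Their sum is $\log(T|\bx|_s^3)+o(\log X)$. It is also at least $\log n$, so it is $\gg\log X$. Murty and Pasten~\cite{mp} proved that the height of $E$ is $O(N_E\log N_E)$, so $\log\max(|a_4|,|a_6|)\ll N_E\log N_E$. By~\eqref{e:curve} and~\eqref{e:covariants}, the sum of the weights is at most $X^3$.

After refining, this sum is the same for all members up to a factor $1+o(1)$. Let $Q$ be the largest value of $|\bx|_s$, and put
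\begin{equation}\label{e:L}
 L=3\log Q+\log T,\qquad \theta=\frac{L}{\log X},\qquad \tau=\lim\frac{\log T}{L}.
\end{equation}
Then $\sum_v\lambda_v=(1+o(1))L$ and $1\ll\theta\le X^3$. We may assume that $\theta$ is bounded or tends to infinity. All large families below are normalized in this way.

Suppose that $\cS$ consists of $\infty$ and some prime factors of an integer of size $X^{O(1)}$. Any set of members splits into $X^{o(1)}$ parts, on each of which
\[
 \sum_{v\in\cS}(\lambda_v-\min\lambda_v)=o(L).
\]
Here the minimum is over the part. Indeed, record the integers $\lfloor\lambda_v/(\theta\sqrt{\log\log X})\rfloor$, whose number and sum are both $o(\log X)$. To \emph{freeze} $\cS$ is to make this partition and to use the minimal weights. If the forms are congruent modulo the relevant primes, a further $X^{o(1)}$ parts make $\bx$ reduce to the same root at each of them. The nearest root at $\infty$ is treated likewise.

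\section{Auxiliary forms}\label{s:auxiliary}

\subsection{Clusters}

Fix $C\ge1$ and $0<\eta<1$, and put $R=X^\eta$. In this section implied constants may depend on $C$, but not on $\eta$ unless this is indicated. A polynomial is \emph{moderate} if it is integral, of degree at most $C$ and of norm at most $X^C$.

Let $F_t=F_0+t_1F_1+\dots+t_kF_k$ be a moderate family of cubic forms, with $0\le k\le4$, and let $1\le R_i\le R$. A \emph{cluster} is a set $\cC$ of points $(t,\bx)\in\ZZ^k\times\ZZ^2$, with distinct values of $j(F_t,\bx)$, such that
\[
 |t_i|\le R_i,\qquad |\bx|_s\le QR,\qquad D(F_t)F_t(\bx)\ne0.
\]

A \emph{chart} for $G\in\ZZ[t]$ consists of $\bu\in\ZZ[t]^2$ and $\bw\in\{(1,0),(0,1)\}$ with $G\mid F_t(\bu)$ in $\ZZ[t]$. It \emph{covers} a prime $p$ at $(t,\bx)$ if $p\mid G(t)$, $p\nmid\det(\bu(t),\bw)$, and $\bx\bmod p$ is a nonzero multiple of $\bu(t)$ and a simple root of $F_t$. We use places in the following ways, with charts of degree at most $C$.

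\begin{enumerate}
\item[(a)] A prime $p$ is \emph{fixed}, with weight $e\log p$, if $p^e\mid F_t(\bx)$ on $\cC$ and one chart for a constant $p^f$ covers $p$ at every point, where $f\ge e/(C\theta)$. It is \emph{weakly fixed} if only $f\ge\eta e/(C\theta)$ is required, but $\bu$ is constant and $p^f$ divides $F_1,\dots,F_k$.

\item[(b)] The place $\infty$ is \emph{fixed}, with weight $\lambda_\infty$, if for some $T'>0$ the forms $\tilde F_i=F_i(sx,y/s)/T'$ satisfy
\[
 \|\tilde F_0\|\le X^{o(1)},\quad |D(\tilde F_0)|\ge1,\quad R_i\|\tilde F_i\|\le X^{-1/C}\quad(i\ge1),
\]
and $|F_t(\bx)|\le T'|\bx|_s^3e^{-\lambda_\infty}$ on $\cC$. The same root of $\tilde F_0$ must be nearest to $(x/s:sy)$ at all points. It is \emph{weakly fixed} if this holds with $R^{-1/C}$ in place of $X^{-1/C}$.

\item[(c)] There may be one moderate polynomial $G$, nonzero at every point, with a moderate chart. Each point then has its own set $\cM$ of \emph{moving} primes, covered by this chart, with exponents $e_p=v_p(F_t(\bx))$. We choose $X^{1/C}\le Y\le X^C$ with $Y\ge\|G\|$ and $Y\ge\prod_{\cM}p$ at all points.
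\end{enumerate}

No place is used twice, places of weight zero are omitted, and the total weight is at most $2L$. Let $\lambda$ and $\lambda'$ be the total weights of the fixed and weakly fixed places. At each point put
\begin{equation}\label{e:gamma}
 m_h=\sum_{p\in\cM,\ e_p\ge h}\log p,\qquad
 \Gamma=\frac1{\log Y}\sum_{h\ge1}m_h^2.
\end{equation}
If (c) is not used, take $G=1$ and $\Gamma=0$. The cluster is \emph{strong} if one of the following holds:
\begin{align}
 &\lambda+\Gamma\ge2\log Q+L/C\quad\text{at every point};\label{e:strong1}\\
 &\lambda\ge2\log Q-o(L)\quad\text{and}\quad\lambda'\ge L/C.\label{e:strong2}
\end{align}

\begin{lemma}\label{L:hensel}
A chart $(\bu,\bw)$ for $G$ gives, for every $m\ge1$, a chart $(\bu_m,\bw)$ for $G^m$ covering the same primes. It has degree $O(m)$, and norm $X^{O(m)}$ if $\bu$ is moderate. For a weakly fixed prime, $\bu_m\in\ZZ[p^ft]^2$.
\end{lemma}

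\begin{proof}
Write $F_t(\bu+z\bw)=a+bz+cz^2+dz^3$. Then $G\mid a$, and $b(t)$ is a unit at every covered prime. This cubic has a formal root $b\sum_{i\ge1}\zeta_i(a/b^2)^i$, where $\zeta_i$ is an integral polynomial in $c$ and $bd$ of degree less than $i$ and norm $e^{O(i)}$. Take
\[
 \bu_m=b^{2m}\bu+\sum_{i\le m}\zeta_ia^ib^{2m-2i+1}\bw.
\]
Then $a^m\mid F_t(\bu_m)$ as a polynomial identity in $a,b,c,d$.
\end{proof}

\subsection{The construction}

Let $V$ be irreducible of degree at most $d_*$, and suppose that the points of $\cC$ above $V$ are $d_1$-dense. The linear map $\Xi\mapsto(\Xi\bx)\cdot\nabla F$, from $2\times2$ matrices to cubic forms, has determinant $\pm3D(F)$. For each vector field $\partial$ of Lemma~\ref{L:normal} there is therefore a matrix $\Xi$ over $\ZZ[t]$ such that the derivation
\begin{equation}\label{e:derivation}
 \mathfrak d=G\cdot\bigl(3D(F_t)\partial+(\Xi\bx)\cdot\nabla_{\bx}\bigr)
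\end{equation}
annihilates $F_t(\bx)$. Its coefficients have bounded degree and norm $X^{O(1)}$. It preserves the ideals generated by $G$ and by $I(V)$. A \emph{derivative of order $S$} means a product of $S$ such derivations.

Let $A\ge1$ be a fixed integer, and let $B$ be an integer with $\theta\le B\le X^4$. Put $N=N(B)$. For $1\le W\le e^{O_A(L)}$, consider the box of forms
\[
 P=\sum_{i=0}^AP^{(i)}(t)x^{A-i}y^i,
\]
where $P^{(i)}$ is standard, of degree at most $B$, with integer coefficients in $[0,Ws^{2i-A}]$. The box has at least $W^{(A+1)N}$ elements. Given integers $\kappa_1\ge\dots\ge\kappa_A\ge0$ of size $O_A(\theta)$, put
\begin{align*}
 \Omega&=\frac A2\lambda+\frac{\log Y}{A+1}\sum_{i=1}^Ai\kappa_i,\\
 \cE&=C_1B\log R+C_2\Bigl(\frac\theta B+\eta\Bigr)L
   +\frac{C_1}{A}\Bigl(1+\frac L{B\log R}\Bigr)^5B\log R.
\end{align*}
The last term is omitted if no place is weakly fixed. Here $C_1$ is large in terms of $C$, and $C_2$ is large in terms of $C$ and $A$.

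\begin{lemma}\label{L:construction}
The box has a subset of size at least $(We^{-\Omega-\cE})^{(A+1)N}$ with the following property. Let $P$ be a difference of two of its elements, and let $0\le S\le\theta$. Then the derivatives of $P$ of order $S$ vanish at each point of $\cC$ above $V$ for which
\begin{equation}\label{e:vanishing}
 \log W+A\log Q+\cE+C_1S\log X
 <A\lambda+\lambda'+\sum_{p\in\cM}\sum_{i=1}^A\min(\kappa_i,e_p)\log p.
\end{equation}
\end{lemma}

\begin{proof}
Put $I=I(V)\cap\ZZ[t]$. Let $A_v=A$ at a fixed place and $A_v=1$ at a weakly fixed place. We divide the box into classes, so that the difference of two forms in one class satisfies certain local conditions. The \emph{cost} of a condition is the logarithm of the factor by which it reduces the guaranteed size of the largest class.

\emph{Moving primes.} Put $\psi_j=\sum_{i>j}\kappa_i$, and take $m=\psi_0+1$ in Lemma~\ref{L:hensel}. Write $P(\bu_m+z\bw)=\sum_jP_j(t)z^j$. We require
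\begin{equation}\label{e:moving}
 P_j\in(G^{\psi_j})+I,\qquad 0\le j<A.
\end{equation}
The $P_j$ have degree at most $B'=B+O_A(\theta)$ and norm at most $W'=e^{O_A(L)}$. Adjoin to $P$ standard polynomials $U_j$ of degree at most $B$, with integer coefficients in $[0,W'Y^{-\psi_j}]$. There are at least $(W'Y^{-\psi_j})^N$ choices for $U_j$.

We classify by $(P_j-G^{\psi_j}U_j)^\flat$, which takes at most $(W'R^{O(B')})^{N(B')}$ values by Lemma~\ref{L:normal}. Within a class $P$ determines $U_j$, since $I$ is prime and $G\notin I$. As $N(B')=N(1+O_A(\theta/B))$, the cost for each $j$ is at most
\[
 N\bigl(\psi_j\log Y+O(B\log R)+O_A((\theta/B+\eta)L)\bigr).
\]

\emph{Fixed and weakly fixed primes.} Define $P_j$ in the same way, from a chart for $p^{fm}$ with $m=\lceil A_pe/f\rceil$. We require, in $\ZZ_{(p)}[t]$, that
\begin{equation}\label{e:fixed}
 P_j\in(p^{(A_p-j)e})+(I),\qquad 0\le j<A_p.
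\end{equation}
At a fixed prime, $P_j$ has degree at most $B'=B+O_A(\theta)$. At a weakly fixed prime, $\bu_m\in\ZZ[p^ft]^2$. Modulo $p^e$, we may then replace $P_0$ by its truncation to degree $B'=B+O(L/\log R)$, where the constant does not depend on $A$. Classify by the residue of $g^{B'}P_j^\flat$ modulo $p^{(A_p-j)e+B'v_p(g)}$. This costs
\[
 N(B')\bigl((A_p-j)e+B'v_p(g)\bigr)\log p.
\]
Note that $\sum_pv_p(g)\log p\ll\log R$.

\emph{The infinite place.} We may ignore it if $\lambda_\infty\le\log R$, as the loss is absorbed by $\cE$. Put $M=X^{1/2C}$ if it is fixed, and $M=R^{1/2C}$ if it is weakly fixed. By Rouch\'e's theorem, the distinguished root of $\tilde F_t$ is holomorphic for $|t_i|\le MR_i$. By symmetry we may write it as $(\alpha(t):1)$ with $|\alpha|\le2$. Put $\ell=x/s-\alpha(t)sy$. On $\cC$ we have
\[
 |\ell|\le|\bx|_se^{-\lambda_\infty}X^{o(1)}.
\]
The separation of the roots then shows that $\alpha$ has real Taylor coefficients.

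Write $P=\sum_jP_j(t)(sy)^{A-j}\ell^j$. Truncate the power series $P_j$ at degree $B'=B+\lceil2A_\infty\lambda_\infty/\log M\rceil$. This $B'$ satisfies the same bounds as at the primes. For $|t_i|\le2R_i$, the tail is at most $WR^{O(B)}e^{-A_\infty\lambda_\infty}$. The standard representative of the truncation has norm at most $WR^{O(B')}$. For $j<A_\infty$, classify its coefficients in intervals of length
\[
 We^{-(A_\infty-j)\lambda_\infty}(2R)^{-B'}/N(B').
\]
This costs $N(B')((A_\infty-j)\lambda_\infty+O(B'\log R))$. For a difference of two forms in one class, each $P_j$ is then congruent modulo $I(V)$ to a holomorphic $E_j$ with
\begin{equation}\label{e:arch}
 |E_j(t)|\le WR^{O(B)}e^{-\max(A_\infty-j,0)\lambda_\infty},\qquad |t_i|\le2R_i.
\end{equation}

Since $\sum_j\psi_j=\sum_ii\kappa_i$, the total cost is at most $(A+1)N(\Omega+\cE)$. Here Lemma~\ref{L:normal}(1) bounds $N(B')/N$ at the weakly fixed places, which impose a condition only for $j=0$. This gives the required subset. It remains to estimate the derivatives of a difference $P$ at a point $(t_0,\bx_0)$. Their values are integers.

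Let $p$ be moving. Localize $\ZZ[t,\bx]$ at the ideal $(p,t-t_0,\bx-\bx_0)$, and write $\bx=\xi\bu_m+z\bw$ in this ring. Then $\xi$ is a unit. Since the root is simple, $F_t(\bx)-\xi^3F_t(\bu_m)$ is a unit times $z$. Hence $z\in(F_t(\bx),G^m)$, and~\eqref{e:moving} gives
\[
 P\in(I)+\sum_{j=0}^A\bigl(G^{\psi_j}F_t(\bx)^j\bigr).
\]
This ideal is preserved by~\eqref{e:derivation}. So every derivative of $P$ has valuation at least
\[
 \min_j(\psi_j+je_p)\ge\sum_i\min(\kappa_i,e_p)
\]
at the point. In the same way, \eqref{e:fixed} gives valuation at least $A_pe$ at a fixed or weakly fixed prime.

At infinity, $\ell$ is a simple factor of $F_t$, so $\mathfrak d\ell$ is a multiple of $\ell$. Thus differentiation never lowers the power of $\ell$. Cauchy's estimates and~\eqref{e:arch} bound a derivative of order $S\le X^3$ by
\[
 WR^{O(B)}X^{O(S)+o(1)}(QR)^Ae^{-A_\infty\lambda_\infty}.
\]
If $\infty$ is not used, this holds trivially without the last factor. Under~\eqref{e:vanishing}, the integer is smaller than its known divisor, and so it is zero.
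\end{proof}

\begin{lemma}\label{L:auxiliary}
Let $\cC$ be strong, and let $\eta$ be small in terms of $C$. There are $O(1)$ integral forms $P$, nonzero on $V$, of degree $A=O(1)$ in $\bx$, degree $O_\eta(\theta)$ in $t$ and norm $e^{O(L)}$, with the following property. At each point of $\cC$ above $V$, one of them vanishes together with all its derivatives of order at most $c\theta$, where $c>0$ depends only on $C$.
\end{lemma}

\begin{proof}
Take $B=\lceil\beta L/\log R\rceil$, with $0<\beta\le1$ to be chosen, and $W=2e^{\Omega+\cE}$. Lemma~\ref{L:construction} gives a nonzero $P$, and
\[
 \cE=O(\beta L)+O_\beta(L/A)+O_{A,\beta}(\eta L).
\]
It suffices to show that the right side of~\eqref{e:vanishing} exceeds $\Omega+A\log Q+2\cE$ by $\gg L$.

Under~\eqref{e:strong2}, take all $\kappa_i=0$. The excess is at least $L/C-o(L)-2\cE$. Choose $\beta$ small, then $A$ large, and then $\eta$ small.

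Under~\eqref{e:strong1}, fix a point and let $\kappa_i$ count the $h\ge1$ with $m_h>i\log Y/(A+1)$. Then $\kappa_i\ll A\theta$. The net contribution of the moving primes is
\[
 \sum_{h\ge1}\sum_{i=1}^A\max\Bigl(m_h-\frac{i\log Y}{A+1},0\Bigr)
 \ge\sum_{h\ge1}\Bigl(\frac{(A+1)m_h^2}{2\log Y}-m_h\Bigr)
 \ge\frac A2\Gamma-2L.
\]
Round each $\kappa_i$ down to a multiple of $\lceil\theta/A\rceil$. This loses $O(L)$ and leaves $O_A(1)$ possible sequences. The excess is now at least $AL/2C-O(L)-2\cE$. Take $\beta=1$, then $A$ large, and then $\eta$ small.
\end{proof}

Taking $V$ to be a point shows that a strong cluster has $O(1)$ points above each $t$. We always take $\eta$ small enough for this lemma.

\subsection{Counting on the auxiliary forms}

\begin{proposition}\label{P:large}
If $\theta\to\infty$, then a strong cluster has $O_\eta(R^{1/50})$ points.
\end{proposition}

\begin{proof}
We verify the hypothesis of Lemma~\ref{L:descent}. We may assume that $\dim V\ge1$ and that the points above $V$ are $d_1$-dense. It suffices to treat the smooth points belonging to one form $P$ of Lemma~\ref{L:auxiliary}.

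The derivatives of $P$ span a space over $\CC(V)$ of dimension $m\le A+1$. It has a basis $\mathfrak D_1P,\dots,\mathfrak D_mP$ of derivatives of order at most $A$. Let $w(t)$ be an $m\times m$ minor of their coefficient matrix that is nonzero on $V$. It has degree $O_\eta(\theta)$.

Near one of our points $(t_0,\bx_0)$ there is a holomorphic matrix $\Phi(t)$ with $\Phi(t_0)=1$ and $F_t(\Phi(t)\mathbf z)=F_{t_0}(\mathbf z)$. In the coordinates $(t,\mathbf z)$, the derivation~\eqref{e:derivation} becomes $3GD(F_t)\partial$. Write $P=\sum_lg_l(t)P_l(\mathbf z)$ on $V$, where the $g_l$ and the $P_l$ are both linearly independent over $\CC$. By the Wronskian criterion there are exactly $m$ terms. Hence $w$ is a holomorphic multiple of $\det(\mathfrak D_ig_l)$.

The function $\sum_lP_l(\bx_0)g_l$ vanishes to order at least $c\theta$ at $t_0$. If some $P_l(\bx_0)\ne0$, a column operation shows that $w$ vanishes there to order at least $c\theta-A$. By Lemma~\ref{L:multiplicity}, these points are not $d$-dense for some $d=O_\eta(1)$.

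Otherwise $P$ vanishes identically on $\bx=\Phi(t)\bx_0$, where $j$ is constant. Then one of the at most $A$ roots of $P$ over the algebraic closure of $\CC(V)$ has $j=j(F_{t_0},\bx_0)$. This happens for at most $A$ points.
\end{proof}

\begin{proposition}\label{P:bounded}
Suppose that $\theta$ is bounded, $k\ge1$, and $\cC$ is a strong cluster with $R^{k-o(1)}$ points. Suppose that each $\bx$ is primitive, and that every prime factor of $F_t(\bx)$ divides $mG(t)$, for one positive integer $m\le X^C$.

Then there is $\bp\in\ZZ[t]^2$, with coprime entries of bounded degree and norm $X^{O(1)}$, such that $\bp(t)$ is a nonzero multiple of $\bx$ at $R^{k-o(1)}$ points. Moreover, $F_t(\bp)$ divides a power of $G$ in $\QQ[t]$.
\end{proposition}

\begin{proof}
Degrees may depend on $\eta$ in this proof. Apply Lemma~\ref{L:auxiliary} with $V=\mathbb A^k$. Some irreducible factor $P$ of an auxiliary form vanishes at $R^{k-o(1)}$ points. It has norm $X^{O(1)}$ by Gelfond's inequality, and it involves $\bx$. It is absolutely irreducible, as otherwise its rational zeros would lie above $O(R^{k-1})$ values of $t$.

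We shall restrict to parallel lines. Suppose that a property of lines holds outside a proper closed set of bounded degree. Then we can choose a bounded integral direction so that it holds on the lines through all but $O(R^{k-1})$ of the values of $t$. There are $O(R^{k-1})$ lines in this direction to consider.

Suppose that $P$ has degree at least $2$ in $\bx$, with leading coefficient $a(t)$. Where $a(t)\ne0$, the number $z=a(t)x/y$ is an integer root of an absolutely irreducible polynomial that is monic in $z$. By Bertini's theorem, this polynomial remains absolutely irreducible on a generic line. Then~\eqref{e:hb} allows only $R^{k-1/2+o(1)}$ points. So $P$ is linear in $\bx$, and this gives $\bp$.

Let $f$ be a primitive nonconstant irreducible factor of $F_t(\bp)$ that does not divide $G$. On a generic line, $f$ is nonconstant and coprime to $G$, and the entries of $\bp$ are coprime. There $\bp(t)=g\bx$, where $g$ divides a nonzero resultant of size $X^{O(1)}$. A prime dividing $f(t)$ divides $gmG(t)$. It therefore divides a nonzero integer of size $X^{O(1)}$ that depends only on the line. Thus $f$ takes $X^{o(1)}$ values at our points on the line. This allows only $R^{k-1+o(1)}$ points in all, a contradiction.
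\end{proof}

\section{The unramified primes}\label{s:unramified}

In this section $F_t=F$ is constant. After freezing, any place common to the members under consideration is fixed. At a prime we take $f=e$, and let $\bu$ be the vector of one member.

\begin{proposition}\label{P:ignore}
There is no large family in which every $n$ has a divisor $m\ge X^c$ with $\sum_{p\mid m}\lambda_p\le(1/3-c)L$.
\end{proposition}

\begin{proof}
There are at most $X^{1-c+o(1)}$ choices of $(F,n/m)$. Take a most frequent one, and freeze $\infty$ and the primes dividing $Dn/m$. We obtain a cluster with $k=0$ and at least $X^{c-o(1)}$ points. It satisfies~\eqref{e:strong1}, since $2\log Q\le2L/3$. But such a cluster has $O(1)$ points.
\end{proof}

\begin{proposition}\label{P:prime}
Suppose that every member has a prime $p\mid n$ with $p\sim p_0\ge X^c$. Put $\nu=\lim\log p/\log|D|\in(0,\infty]$ and $w=\lim\lambda_p/L$. Then $\nu\le1/2$ and
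\[
 w\ge\frac1{3(1-\nu)}.
\]
In type I we have the stronger bound $w\ge(1+6\nu)/(3+6\nu)$.
\end{proposition}

\begin{proof}
Fix $(F,n/p)$, and freeze $\infty$ and the primes dividing $Dn/p$. We can retain $p_0^{1-o(1)}$ members with distinct $p$. We shall find a cluster with $k=1$ and $R^{1-o(1)}$ points, in which $p$ is moving and $\deg G\le3$. Then
\[
 \lambda+\Gamma=L-\lambda_p\Bigl(1-\frac{\log p}{\log Y}\Bigr)+o(L).
\]
In each construction, we first retain half of the members so that $\bw$ is the same for all.

Suppose that $\nu>1/2$. Let $\bu$ be a shortest nonzero vector, for $|\cdot|_s$, with $p\mid\det(\bu,\bx)$. Then $|\bu|_s\le p^{1/2}$, so $\bu$ is nonzero modulo $p$ and primitive. Write $F(\bu)=ap$, where $|a|\le Tp_0^{1/2}X^{o(1)}\le p_0X^{-c'}$ for some $c'>0$. If $a=0$ for half of the members, fix $\bu$ and take $G=p_1+t$ on a suitable interval.

Otherwise suppose that $|a|\sim a_0$. As in Bombieri and Schmidt~\cite{bs}, the vector $\bu$ lies in one of $X^{o(1)}$ lattices of index $|a|$ on which $F$ is divisible by $a$. One choice of $a$ and of the lattice accounts for $p_0^{1-o(1)}/a_0$ distinct primitive vectors. That lattice has $O(p_0/a_0)$ points with $|\bu|_s\ll p_0^{1/2}$, and its shortest vector $\mathbf b$ has $|\mathbf b|_s\ll a_0^{1/2}$. So some segment $\bu_0+t\mathbf b$, with $0\le t<R$, contains $R^{1-o(1)}$ of our vectors. Take $G=F(\bu_0+t\mathbf b)/a$. Interpolation gives $\|G\|\le p_0R^{O(1)}$. In either case $\lambda+\Gamma\ge(1-O(\eta))L$, so the cluster is strong.

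Now suppose that $\nu\le1/2$. In type I choose $\bu$ as before. In type II choose $\bu=(u,1)$ with $0\le u<p$, unless $p\mid y$, when we take $\bu=(1,0)$ and $G=p_1+t$. Apart from this last case $F(\bu)\ne0$, so each $\bu$ arises from $O(1)$ members. There are $O(p_0)$ possible vectors. We may therefore take $G=F(\bu_0+(t,0))$ on a suitable segment.

This allows $Y=Tp_0^{3/2}X^{o(1)}$ in type I and $Y=T^4X^{o(1)}$ in type II. Thus $1-\log p/\log Y$ tends to $(1+2\nu)/(1+6\nu)$ and $1-\nu$, respectively. If the asserted bound for $w$ fails, the cluster is strong.

It remains to rule out these strong clusters. If $\theta\to\infty$, use Proposition~\ref{P:large}. If $\theta$ is bounded, we may assume from the start that $F(\bx)=mp^e$, with $m$ and $e$ the same for all $p_0^{1-o(1)}$ members.

Suppose that $e=1$. The vectors $\bx$ lie in $X^{o(1)}$ lattices of index $|m|$. Those with $|\bx|_s\sim U$ lie in $O(1)$ symmetric convex regions of area at most
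\[
 \min(U^2,|m|p_0/U)X^{o(1)}\le(|m|p_0)^{2/3}X^{o(1)}.
\]
Such regions contain at most $p_0^{2/3}X^{o(1)}$ primitive lattice vectors, which is too few.

Thus $e\ge2$. Proposition~\ref{P:bounded} gives $\bp$ such that $F(\bp(t))$ has at most three distinct roots. The map $\bp:\mathbb P^1\to\mathbb P^1$ has degree $d\ge1$, since the values of $j$ are distinct. By Riemann--Hurwitz, the roots of $F$ have at least $d+2$ preimages. Hence $d\le2$, at least two preimages are simple, and $F(\bp(t))$ has a simple root. We have $F(\bp(t))=g^3mp^e$, where $g$ takes $X^{o(1)}$ values. For each $g$ this is an absolutely irreducible curve in $(t,p)$. So~\eqref{e:hb} allows only $R^{1/2+o(1)}$ points, a contradiction.
\end{proof}

\section{The ramified primes}\label{s:ramified}

Assume that $\log T\gg\log X$, and put $\nu=\lim\log n/\log|D|$. We reserve the word \emph{ramified} for primes $p\ge5$ with $p\parallel D$. Their product is $|D|X^{-o(1)}$. Give them masses $\mu(p)$ proportional to $\log p$, with total mass $1$. Let $\mathcal P_h$ be the set of ramified primes with $e_p\ge h$, and put $\mu_h=\mu(\mathcal P_h)$. For a proper subset $\cQ$ of the ramified primes, define
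\[
 x_h=\mu(\mathcal P_h\setminus\cQ),\qquad y_h=1-\mu(\mathcal P_h\cup\cQ),\qquad
 \loss(\cQ)=\frac{\log|D|}{L}\sum_{h\ge1}\frac{x_hy_h}{x_h+y_h}.
\]
No summand increases when $\cQ$ is enlarged. In particular, each is at most $\mu_h(1-\mu_h)$.

One chart for $D(F_t)$ covers all ramified primes with $e_p>0$. In type II take $\bu=(1,0)$ and $\bw=(0,1)$. In type I take $\bw=(1,0)$ and
\begin{equation}\label{e:chart}
 \bu=\bigl(4abc-9a^2d-b^3,\ a(b^2-3ac)\bigr),
\end{equation}
where $a,b,c,d$ are the coefficients of $F_t$. For the form $a(x-\rho y)^2(x-\alpha y)$, this vector equals $a^3(\rho-\alpha)^2(\alpha,1)$. This proves the covering property. It also gives $D(F)\mid F(\bu)$, since the discriminant is an irreducible primitive polynomial.

\begin{proposition}\label{P:ramified}
Suppose that each member has a set $\cQ$ with $\mu(\cQ)\to\sigma$. In type I assume that $2\sigma+\nu<1$ and $\sigma+\nu<3/4$. In type II assume that $\sigma+\nu<1$. Then we cannot have
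\[
 \loss(\cQ)\le\tfrac13+\tfrac23\tau-c
\]
for all members.
\end{proposition}

\begin{proof}
Let $q\sim q_0$ be the product of $\cQ$, and let $n'$ be the part of $n$ prime to $6$.

In type I, assign each member to the lattice $\Lambda(q,n',\rho)$, where $\rho$ is the double root modulo $q$ and $\rho\equiv x/y\pmod{n'}$. Put $U=TX^{-c'}$, with $c'>0$ small. By~\eqref{e:transfer} and Lemma~\ref{L:lattices}, the lattices with $\Lambda^*(U)\ne0$ receive at most $X^{1-c'}$ members. Discard these. Each remaining lattice has a basis $\mathbf b_1,\dots,\mathbf b_k$ of norm $O(U)$, with $k=4$.

In type II, classify by $(q,n',d\bmod qn')$. There are $O(q_0n_0^2)$ classes, since $q\mid c-4d$. Each is a progression with difference $\mathbf b_1=qn'y^3$, where $qn'\le T^4X^{-c'}$. Here $k=1$. In both types, the classes together contain at most $X^{1+o(1)}$ forms of the relevant size.

In each class, freeze $\infty$ and the primes dividing $6qn$. Take $C$ large in terms of $c$ and $c'$. For those primes with $p\le3$ or with frozen exponent $e>C\theta$, put $f_p=\lceil e/C\theta\rceil$. Then $M=\prod p^{f_p}\le X^{3/C}$. Tile the class by translates of
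\[
 \{t_1M\mathbf b_1+\dots+t_kM\mathbf b_k:0\le t_i<R\}.
\]
At most $X^{1+o(1)}R^{-k}$ tiles contain members, so one contains at least $R^{k-o(1)}$ of them. Taking one member as the origin gives a cluster.

The place $\infty$ is fixed, since the tile is short. The primes dividing $M$ are fixed by constant charts. The other primes dividing $n'$ or $q$ are fixed with $f=1$, by a constant chart or by the chart for the discriminant. The ramified primes outside $\cQ$ are moving, with $G=D(F_t)/q$ and $Y=T^4X^{o(1)}/q$. By~\eqref{e:gamma},
\begin{equation}\label{e:gain}
 \lambda+\Gamma=(1-\loss(\cQ)+o(1))L.
\end{equation}
Since $2\log Q=(\frac23-\frac23\tau+o(1))L$, the cluster is strong. This contradicts Proposition~\ref{P:large} if $\theta\to\infty$.

If $\theta$ is bounded, Proposition~\ref{P:bounded} gives $\bp$ such that $F_t(\bp)$ divides a power of $D(F_t)$. In type I, the map $t\mapsto F_t$ is an affine isomorphism onto the space of cubic forms. We may thus substitute $F_t=\ell_1\ell_2\ell_3$, with generic linear forms $\ell_i$. Their pairwise determinants $[12],[23],[31]$ are irreducible and algebraically independent. Each term of the identity
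\[
 [23]\ell_1(\bp)+[31]\ell_2(\bp)+[12]\ell_3(\bp)=0
\]
is a nonzero constant times a monomial in these determinants. The three terms are therefore proportional. In type II the same argument applies with monomials in $\sqrt D$. In both cases the cross-ratio, and hence $j(F_t,\bp)$, is constant. This is impossible in a cluster with more than one point on $\bp$.
\end{proof}

\begin{corollary}\label{C:reduction}
Every large family has a refinement of type I with $n=X^{o(1)}$.
\end{corollary}

\begin{proof}
By Proposition~\ref{P:ignore}, no refinement has $n$ equal to a product of four factors, each at least $X^c$. Splitting the small primes greedily, we may therefore assume that $n=p_1\cdots p_mX^{o(1)}$, with $m\le3$ and primes $p_i\ge X^c$. Let $\nu_i,w_i$ be as in Proposition~\ref{P:prime}. Then $\nu_i\le1/2$, so $\log T\gg\log X$. Also $w_i>1/3$, so $m\le2$.

If $m=2$, then $\sum_i(1-\nu_i)^{-1}\le3$, which gives $\nu\le2/3$. But $\loss(\varnothing)\le1-w_1-w_2+o(1)$, contrary to Proposition~\ref{P:ramified}.

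If $m\le1$, put $w=w_1$ when $m=1$ and $w=0$ otherwise. Order the ramified primes by decreasing $e_p$, and let $\cQ$ be the longest initial segment of mass at most $\beta$. For each $h$, either $x_h=0$ or $\mu_h>\beta$. Thus
\[
 \loss(\cQ)\le(1-\beta)(1-w)+o(1).
\]
In type II we let $\beta$ approach $1-\nu$ from below. The bound approaches $\nu(1-w)<1/3$, a contradiction. In type I with $m=1$, we let $\beta$ approach $(1-\nu)/2$. The limit of the bound is at most
\[
 \frac{1+\nu}{2}\cdot\frac{2}{3+6\nu}<\frac13,
\]
again a contradiction.
\end{proof}

\section{The critical range}\label{s:critical}

From now on the family has type I and $n=X^{o(1)}$. Thus $T=X^{1/4+o(1)}$, and we may assume that $n$ is the same for all members. Note that $\theta$ is bounded exactly when $\tau>0$.

\subsection{Enlarging the forms}

If $\mu(\cQ)=1/2+o(1)$, a typical lattice $\Lambda(q,1,\rho)$ receives only about one member. We make up for this by giving each member many representatives.

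\begin{lemma}\label{L:enlarge}
Suppose that each member has a set $\cQ$ of mass $1/2+o(1)$, with product $q$. Suppose that it also has a set $\cS$ of places, chosen from $\infty$ and the divisors of $6nq$, whose primes have product $X^{o(1)}$. For all large $C$ and small $\eta$ there is a cluster with at least $R^{1/25}$ points and the following properties.
\begin{enumerate}
\item Its points come from members with the same $\cQ$ and $\cS$. The member $(F,(x,y))$ gives the form $F(Zx+hy,Zy)$ and the vector $(Zx-hy,Zy)$, for some $0\le h<Z$. Here $Z\le R^{1/12}$ is a single prime.
\item The places of $\cS$ are weakly fixed, and the other primes of $\cQ$ are fixed with exponents $\min(e_p,\lfloor C\theta\rfloor)$, up to a total loss of weight $o(L)$.
\item The ramified primes outside $\cQ$ are moving, with $G=D(F_t)/q$ and $Y=T^2R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a prime $Z\in[R^{1/12}/2,R^{1/12}]$ that divides $Dn$ for at most half of the members, and discard those. The forms in (1) have norm at most $U=TZ^3X^{o(1)}$ and discriminant $Z^{12}D$. Their double roots modulo $q$ are $\rho-h/Z$. So each member has representatives in $Z$ distinct lattices $\Lambda(q,1,\rho')$. There are $X^{1+o(1)}$ lattices. By~\eqref{e:transfer} and Lemma~\ref{L:lattices}, they contain at most $Z^{12}X^{1+o(1)}$ forms of norm at most $U$ in total.

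In each lattice, classify by $\cS$ and freeze the weights in (2). For a prime $p\in\cS$ with frozen exponent $e$, put $f_p=\lceil e\log Z/40L\rceil$. Then $M=\prod p^{f_p}\le Z^{1/20}$. In a reduced basis $\mathbf b_1,\dots,\mathbf b_4$, the $i$th coordinate ranges over $N_i\asymp1+U/\|\mathbf b_i\|$ integers. Split this range into progressions of difference $M$, with at most $R$ terms and diameter at most $UZ^{-1/20}/\|\mathbf b_i\|$. This needs $O(\min(N_i,Z^{1/10}+N_i/R))$ progressions.

The number of products of progressions is $O(Z^{2/5}+N_1N_2N_3N_4/R)$. Summed over the lattices, this is at most $Z^{2/5}X^{1+o(1)}$. So one product contains representatives of $Z^{3/5-o(1)}$ distinct members. Take one as the origin, and omit the directions in which the progression has one term. The assertions follow, with $T'=TZ^3$ at infinity and the chart~\eqref{e:chart} at the ramified primes outside $\cS$.
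\end{proof}

\subsection{Two large primes}

These clusters are too sparse for Proposition~\ref{P:bounded}. For bounded $\theta$ we use instead the logarithmic derivative argument of Stothers and Mason~\cite{mason}.

\begin{proposition}\label{P:two}
Suppose that $\theta$ is bounded, and that each member has two ramified primes $u,v=X^{1/2+o(1)}$. Then we cannot have both $\lambda_u+\lambda_v\ge2\log Q+cL$ and $Q\ge TX^c$.
\end{proposition}

\begin{proof}
We may assume that $e=e_v$, $e'=e_u$, $D/uv$ and $F(\bx)/(v^eu^{e'})$ are the same for all members. Apply Lemma~\ref{L:enlarge} with $\cQ=\{v\}$ and $\cS=\varnothing$. On the cluster, $F_t(\bx)=\gamma G(t)^{e'}$ for a single rational number $\gamma$. By symmetry, we may retain half of the points and assume that $|y|\ge|x|$.

Choose $\varepsilon$ small, then a large constant $B$, then $d$ large, and finally $\eta$ small. Constants in $O(\varepsilon)$ below do not depend on these choices. Suppose that the points above some $V$, of degree at most $d_*$, are $d$-dense. We shall show that $V$ is a point with only one point of $\cC$ above it. Lemma~\ref{L:descent} then contradicts the size of the cluster.

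Apply Lemma~\ref{L:construction} with $A=1$, $\kappa_1=e'$ and $W=T^{2(e+e')}Q^{-1}X^{-2\varepsilon}$. We have $\cE\le\varepsilon\log X$, and~\eqref{e:vanishing} holds for $S=0$. We obtain at least $(W/(QX^{5\varepsilon}))^N$ linear forms whose differences vanish at all points above $V$. As $W\ge QX^{6\varepsilon}$, one nonzero difference $p_2x-p_1y$ has all coefficients of $p_2$ at most $QX^{6\varepsilon}$ in absolute value. If $V$ is a point we are done, so assume that $\dim V\ge1$.

At each point we have $\bp(t)=g\bx$, where $|g|\le X^{7\varepsilon}$ and $Z^2g\in\ZZ$. Interpolation at the dense set gives $\|p_i\|\le QX^{O(\varepsilon)}$. Put $\Psi=F_t(\bp)$, so that $\Psi(t)=\gamma g^3G(t)^{e'}$ at each point.

Consider the linear equations $a(t)g^3=b(t)$, one for each point. The unknowns are standard polynomials $a$ and $b$, of degrees at most $4e'$ and $3B+1$. We have just found a nonzero solution. Only $O(1)$ columns of the system involve $g$. So Cramer's rule gives a nonzero integral solution of norm $X^{O(\varepsilon)}R^{O_B(1)}=X^{O(\varepsilon)}$. Density shows that $a\Psi=\gamma bG^{e'}$ on $V$, and that $a,b,\Psi$ are all nonzero on $V$.

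Put $H=H_{F_t}(\bp)$, $J=J_{F_t}(\bp)$ and $\Delta=4H^3-J^2$. On $V$, the function $\Delta$ is a constant times $G^{1+2e'}b^2/a^2$. Let $\partial$ be a vector field from Lemma~\ref{L:normal}, and put $\chi=\partial\Delta/\Delta$ and $m=abG$. At a point with $ab\Psi\ne0$, both $m$ and $m\chi$ are integers of size at most $T^2X^{O(\varepsilon)}$. Also
\[
 4H^2\cdot m(3\partial H-\chi H)=J\cdot m(2\partial J-\chi J).
\]
Suppose that this common value is nonzero. By~\eqref{e:covariants}, $\gcd(H^2,J)\le X^{O(\varepsilon)}$. Comparing divisors on the two sides gives
\[
 |J|\le T^4Q^2X^{O(\varepsilon)},\qquad H^2\le T^5Q^3X^{O(\varepsilon)}.
\]
Since $Q\ge TX^c$, this contradicts the first estimate in~\eqref{e:covariants}.

Hence $\partial(H^3/\Delta)$ vanishes at these points, and by density on all of $V$. Thus $j(F_t,\bp)$ is constant on $V$. But density also gives two points with $\Psi\ne0$, and their values of $j$ differ.
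\end{proof}

\subsection{Discriminants of the shape $uv^5$}

One case remains, in which $Q$ and $T$ have the same size.

\begin{proposition}\label{P:five}
There is no large family with $Q=T^{1+o(1)}$ in which each member has $F(\bx)=wv^2$, where $|w|=X^{o(1)}$ and $v=T^{2+o(1)}$ is a ramified prime.
\end{proposition}

\begin{proof}
We may assume that $w$ is the same for all members, and that $|\bx|\asymp Q$ and $v$ lie in dyadic ranges. Let $\ell$ be a primitive linear form vanishing at $\bx$. Choose a real cubic form $F^\circ$ with $F^\circ(\bx)=1$ and $\|F^\circ\|\ll Q^{-3}$. Identify quadratic forms with $\RR^3$. There is a vector $\mathbf g\in\RR^3$ such that the integral cubic forms with value $a\in\ZZ$ at $\bx$ are
\begin{equation}\label{e:value}
 aF^\circ+\ell f,\qquad f\in a\mathbf g+\ZZ^3.
\end{equation}
A member has $\|f\|\le X^{o(1)}$, so each $(\bx,v)$ belongs to $X^{o(1)}$ members. Apply Lemma~\ref{L:bad} with $Z=X^\varepsilon$, for a small $\varepsilon$. The exceptional vectors account for at most $X^{1-c}$ members. So some $\bx$ that is not exceptional occurs with $T^{2-o(1)}$ primes $v$. Fix this $\bx$.

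Let $\langle\cdot\rangle$ denote distance to $\ZZ^3$. There is an absolute $c>0$ such that $\min_{1\le m\le K}\langle m^2\mathbf g\rangle\ll K^{-c}$ for all $\mathbf g\in\RR^3$ (see~\cite{schmidt}). Choose $m_1\le R^{O(1)}$ with $\langle m_1^2w\mathbf g\rangle\le R^{-14}$. Split the range of $v$ into progressions $v_1+m_1h$ with about $R^5$ terms. For each, Dirichlet's theorem gives $m_2\ll R^3$ with $\langle2m_1m_2v_1w\mathbf g\rangle\le1/R$. Split again into progressions $v_0+mh$ with about $R$ terms, where $m=m_1m_2$. Then
\[
 \langle2mv_0w\mathbf g\rangle\ll R^{-1},\qquad \langle m^2w\mathbf g\rangle\ll R^{-2}.
\]
One of these progressions contains $R^{1-o(1)}$ of our primes.

Let $F_1,F_2$ be the forms~\eqref{e:value} with values $2mv_0w$ and $m^2w$, and with $f$ as small as possible. Both have norm at most $Q$. For a member with $v=v_0+mh$, the form $F-hF_1-h^2F_2$ has value $wv_0^2$ at $\bx$, and its $f$ has norm $X^{o(1)}$. So it equals a single form $F_0$ for $R^{1-o(1)}$ primes $v$. Put
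\[
 F^*=m^2F_0-mv_0F_1+v_0^2F_2.
\]
For each of these members $F^*\equiv m^2F\pmod v$, so $v\mid D(F^*)$. Since $|D(F^*)|\le X^{O(1)}$, we must have $D(F^*)=0$. Now $\|F_2-F^*/v_0^2\|\ll Qm/v_0$, and hence $|D(F_2)|\le Q^2R^{O(1)}$. For small $\eta$, the form $F_2$ shows that $\bx$ is exceptional.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

By Lemma~\ref{L:exists} and Corollary~\ref{C:reduction}, it remains to rule out a large family of type I with $n=X^{o(1)}$.

\subsection{The limiting distribution of the exponents}

For each member, arrange the ramified primes by decreasing $e_p$ as consecutive subintervals of $[0,1]$, with lengths $\mu(p)$. Consider the set of their endpoints. Consider also the probability measure that places mass $\sum_{p\in\mathcal P_h}\log p/\sum_v\lambda_v$ at $\mu_h$ for each $h\ge1$, and its remaining mass at $0$. After refining, the sets converge in the Hausdorff metric to a closed set $\cK$. The measures converge weakly to a probability measure $\pi$ on $\cK$.

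Let $\cQ$ be a finite union of intervals with endpoints in $\cK$, of length $|\cQ|\le1/2$. Put $\phi_\cQ(0)=0$ and, for $0<z\le1$,
\[
 \phi_\cQ(z)=\frac{xy}{z(x+y)},\qquad x=|[0,z]\setminus\cQ|,\quad y=|[z,1]\setminus\cQ|.
\]
Then $\phi_\cQ(z)\le1-z$. We claim that
\begin{equation}\label{e:constraint}
 \int\phi_\cQ\,d\pi\ge\frac13+\frac23\tau\qquad\text{whenever }|\cQ|<\frac12.
\end{equation}
Indeed, approximate $\cQ$ by a set of primes, and adjoin the longest initial segment of mass at most a small $\varepsilon$. The terms with $\mu_h\le\varepsilon$ then contribute nothing to the loss. So the loss is at most $\int\phi_\cQ\,d\pi+o(1)$, and Proposition~\ref{P:ramified} applies.

Suppose that $1/2$ lies in a gap $(a,b)$ of $\cK$. Then $\frac23\phi_{[0,a]}+\frac13\phi_{[b,1]}<\frac13$ throughout $\cK$, contrary to~\eqref{e:constraint}. Hence $1/2\in\cK$. Taking $\cQ=[0,a]$, with $a$ increasing through $\cK\cap[0,1/2)$, we also obtain
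\begin{equation}\label{e:top}
 \int_{[1/2,1]}(1-z)\,d\pi\ge\frac13+\frac23\tau.
\end{equation}

\subsection{The case $\tau=0$}

Here $\theta\to\infty$. By Proposition~\ref{P:large}, the clusters of Lemma~\ref{L:enlarge} cannot be strong. Take for $\cQ$ an initial segment of mass $1/2+o(1)$, and first let $\cS=\varnothing$. The truncation at $C\theta$ affects only those $h$ with $\mu_h\ll1/C$. Computing as in~\eqref{e:gain}, with $C$ large and $\eta$ small, we find that
\begin{equation}\label{e:half}
 \pi(\{0\})+\int_{[1/2,1]}\frac{(2z-1)(1-z)}{z}\,d\pi\ge\frac13.
\end{equation}
Adding twice~\eqref{e:top} gives
\[
 \pi(\{0\})+\int_{[1/2,1]}\Bigl(1-\frac{(2z-1)^2}{z}\Bigr)d\pi\ge1.
\]
So $\pi$ is supported on $\{0,1/2\}$. By~\eqref{e:top} and~\eqref{e:half}, these points have masses $1/3$ and $2/3$.

It follows that $\mu_{\lfloor2\theta\rfloor}=o(1)$. Otherwise, along a subsequence, all but $o(\theta)$ of the $h\le2\theta$ would have $\mu_h=1/2+o(1)$, giving mass $1$ to $1/2$. Thus the indices $h\le2\theta$ contribute total mass $2/3+o(1)$, which concentrates at $1/2$.

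Now let $\cS$ consist of $\infty$, the primes dividing $6n$, and the ramified primes with $e_p>2\theta$. Its primes have product $X^{o(1)}$. Lemma~\ref{L:enlarge} gives a cluster with
\[
 \lambda=(2/3+o(1))L,\qquad \lambda'=(1/3+o(1))L.
\]
This cluster satisfies~\eqref{e:strong2}, a contradiction.

\subsection{The case $\tau>0$}

By~\eqref{e:constraint}, no convex combination of the functions $\phi_\cQ$ with $|\cQ|<1/2$ is at most $1/3$ throughout $\cK$. We use this to show that $\cK=\{0,1/2,1\}$.

Suppose that $\cK$ has two points in $(0,1/2)$. They split $[0,1/2]$ into three intervals, of lengths $m_1,m_2,m_3$. Let $\cQ_i$ be $[0,1/2]$ with the $i$th interval removed. For $z\le1/2$ we have $\sum_i\phi_{\cQ_i}(z)\le1$. For $z=1/2+w$ with $w\ge0$, concavity in $m_i$ gives
\[
 \frac z3\sum_i\phi_{\cQ_i}(z)
 =\frac13\sum_i\frac{(m_i+w)(\frac12-w)}{m_i+\frac12}
 \le\frac32\Bigl(\frac16+w\Bigr)\Bigl(\frac12-w\Bigr)\le\frac z3.
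\]
So this case is impossible.

In the next two cases we take $\cQ_1,\cQ_2$ of total length $1/2$, with coefficients $\frac23(1-|\cQ_i|)$. These coefficients sum to $1$. The combination is $\frac2{3z}(x_1y_1+x_2y_2)$, so it is enough to check that $x_1y_1+x_2y_2\le z/2$ on $\cK$.

If $\cK\cap(0,1/2)=\{a\}$, take $[0,a]$ and $[a,1/2]$. The sum equals $a/2$ at $z=a$, and equals $z/2-2w^2$ at $z=1/2+w$. If $\cK\cap(0,1/2)$ is empty but $\cK$ contains $b\in(1/2,1)$, take $[1/2,b]$ and $[b,1]$. For $z\ge1/2$ we then have $x_i\le z$ and $y_1+y_2=1-z\le1/2$. Both cases are impossible.

Thus $\cK=\{0,1/2,1\}$. Each member therefore has two ramified primes $u,v=X^{1/2+o(1)}$, and we may assume that their exponents $e_v\ge e_u$ are constant. By~\eqref{e:top},
\[
 1\ge\pi(\{1/2\})=2(e_v-e_u)\tau\ge\frac23+\frac43\tau.
\]
Hence $\tau\le1/4$ and $\lambda_u+\lambda_v\ge2\log Q+(2\tau-o(1))L$. If $\tau<1/4$, then~\eqref{e:L} gives $Q\ge TX^c$, contrary to Proposition~\ref{P:two}.

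If $\tau=1/4$, then $Q=T^{1+o(1)}$ and $e_v-e_u=2$. The total weight is $(4+o(1))\log T$, so $e_v=2$, $e_u=0$ and $|F(\bx)|=v^2X^{o(1)}$. This is excluded by Proposition~\ref{P:five}.

Hence no large family exists, and Theorem~\ref{T:main} follows. \qed

\end{document}
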